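\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Isom}{\operatorname{Isom}}

\begin{document}

\title[Generators in non-negative curvature]
{Generators of fundamental groups and finite isometry groups in non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete $n$-manifold with non-negative sectional curvature.
We prove that $\pi_1(M)$, as well as every finite group of isometries of
$M$, can be generated by at most $Cn$ elements, where $C$ is a universal
constant (one may take $C=1350$). This improves Gromov's exponential bound
to the optimal order of growth. Moreover, the first Betti number of $M$
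over any field is at most $Cn$, and if $\Z_p^k$ acts effectively by
isometries on $M$, then $k\le Cn$, whatever the prime $p$.
\end{abstract}
\maketitle

\section{Introduction}

Few restrictions are known on the topology of manifolds with non-negative
sectional curvature, and two of the most general ones are due to Gromov.
In dimension $n$, both the number of generators of the fundamental group
\cite{Gr1} and the total Betti number over any field \cite{Gr2} are bounded
in terms of $n$ (cf. the survey \cite{Wi}). For the generators he finds
geodesic loops which make angles at least $\pi/3$ with each other. The
resulting bound is exponential in $n$, whereas the flat torus, which is
expected to have the largest Betti numbers, needs only $n$ generators.
Kapovitch--Petrunin--Tuschmann \cite{KPT} and Kapovitch--Wilking \cite{KW}
showed that the fundamental group has a nilpotent subgroup of index bounded
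in terms of $n$. By \cite{KW} this subgroup can be generated by $n$
elements, but the bound on the index is not effective. To our knowledge, no
subexponential bound for the whole group has been published, nor one for
$\dim H_1(M;\Z_p)$ valid for all primes $p$.

This paper is concerned with the following question:

\smallskip
{\it How fast can the number of generators of the fundamental group of a
non-negatively curved manifold grow with the dimension?}
\smallskip

The answer is that the growth is linear.

\begin{thm}\label{t1}
Let $M$ be a complete $n$-manifold with non-negative sectional curvature.
Then $\pi_1(M)$, and each of its subgroups, can be generated by at most
$1350\,n$ elements.
\end{thm}

Because of the torus, this is optimal up to the value of the constant. We
have not tried to optimize the constant, and we do not decide whether $n$
generators always suffice.

Theorem \ref{t1} is deduced from a result on finite groups of isometries,
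whose actions need not be free. Throughout, an Alexandrov space is complete,
connected and of finite dimension $n\ge1$. The symbol $\Isom(X)$ denotes the
full isometry group of $X$, and $\#A$ the number of elements of a set $A$.

\begin{thm}\label{t2}
Let $X$ be an $n$-dimensional Alexandrov space with non-negative curvature.
Then every finite subgroup of $\Isom(X)$ can be generated by at most
$1344\,n+1$ elements.
\end{thm}

All the geometry is contained in the abelian case, where we can estimate
the order of the group.

\begin{thm}\label{t3}
Let $X$ be an $n$-dimensional Alexandrov space with non-negative curvature,
and let $G\subset\Isom(X)$ be a finite abelian group whose exponent divides
$m\ge2$. Then
$$\#G\le m^{1344\,n}.$$
In particular, if $p$ is a prime and $\Z_p^k$ acts effectively on $X$ by
isometries, then $k\le 1344\,n$.
\end{thm}

Note that $\Z_m^n$ and $\Z_2^{2n}$ act on a flat $n$-torus, and that
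$\Z_2^{n+1}$ acts on the round $n$-sphere. Smaller bounds on $k$ are known
in positive curvature under further hypotheses: for even $n$ and $p$ large
in terms of $n$ (Fang--Rong \cite{FR}), for $p=2$ on $4$-manifolds with
definite intersection form (Fang \cite{Fa}), and for actions with a fixed
point, where $k$ is controlled by the isotropy representation
(cf. \cite{KKS}).

Applied to covering spaces, Theorem \ref{t3} gives

\begin{thm}\label{t4}
Let $M$ be a complete $n$-manifold with non-negative sectional curvature.
Then $\dim H_1(M;\mathbb F)\le 1344\,n$ for every field $\mathbb F$.
\end{thm}

The proofs of Theorems \ref{t3} and \ref{t4} are elementary. Those of
Theorems \ref{t1} and \ref{t2} also use a theorem of Guralnick and Lucchini,
which depends on the classification of finite simple groups.

Our proof has some resemblance to the argument with which Fang \cite[\S3]{Fa}, following
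Hsiang--Kleiner \cite{HK}, Grove--Markvorsen \cite{GM} and Yang \cite{Ya},
controls finite isometry groups of $4$-manifolds. There one sums Toponogov's
inequality over all the triangles in a configuration singled out by the
group, and plays the sum against an extent estimate in the space of
directions. In \cite{Fa} the configuration consists of fixed points. Our
groups may act freely, and our configuration is an orbit.

The average over all triangles in the orbit shows that, in an abelian group
of bounded exponent, a sum of $s$ elements of displacement at most $1$ has
displacement $O(\sqrt s)$ (Lemma \ref{type}). It follows that every orbit
point is close to a \emph{reduced} one (Lemma \ref{red}). Reduced points
satisfy an angle inequality of the kind that isolated fixed points satisfy
in an orbit space. They are then counted at all scales at once, by an
estimate for separated sets in the tangent space
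(Proposition \ref{count}).

Several ingredients have predecessors. The averaged comparison inequality
is that of Lang--Schroeder \cite{LS} and Sturm \cite{St}. Its iteration
along a random walk comes from Ohta's work on Markov type \cite{Oh}, and the
passage from random walks to diagonals of cubes is in the spirit of
Naor--Schechtman \cite{NS}. The use of almost non-acute angles between
different scales goes back to \cite{Gr2}.

\section{Preparations}

We first recall what is needed about Alexandrov spaces. Geodesics are
always minimizing.

\begin{thm}[\cite{BGP}, \cite{BBI}]\label{alex}
Let $X$ be an $n$-dimensional Alexandrov space with non-negative curvature.

(i) If geodesics from $o$ to $x$ and from $o$ to $y$ make an angle $\theta$,
then
$$d(x,y)^2\le d(o,x)^2+d(o,y)^2-2\,d(o,x)\,d(o,y)\cos\theta .$$

(ii) Geodesics in $X$ do not branch, and the points whose tangent cone is
isometric to $\R^n$ are dense.

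(iii) If $H\subset\Isom(X)$ is finite, then $X/H$ is an $n$-dimensional
Alexandrov space with non-negative curvature.
\end{thm}

\begin{thm}[\cite{CG1}, \cite{CG2}]\label{cg}
Let $M$ be a complete manifold with non-negative sectional curvature.

(i) $M$ is homotopy equivalent to a closed totally geodesic submanifold.

(ii) If $M$ is closed, its universal cover is isometric to $N\times\R^l$
with $N$ closed, and $\pi_1(M)$ acts on it by product isometries. The
homomorphism $\pi_1(M)\to\Isom(\R^l)$ has finite kernel. Its image is an
extension of a lattice $\Z^l$ by a finite subgroup of $O(l)$.
\end{thm}

The next result is the Sudakov--Fernique inequality.

\begin{thm}[cf. {\cite[\S7.2]{Ve}}]\label{sf}
Let $(Y_t)$ and $(Z_t)$ be centered Gaussian vectors indexed by the same
finite set. If $\E(Y_s-Y_t)^2\le\E(Z_s-Z_t)^2$ for all $s,t$, then
$\E\max_tY_t\le\E\max_tZ_t$.
\end{thm}

\begin{thm}[\cite{Gu}, \cite{Lu}]\label{gl}
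If every Sylow subgroup of a finite group $G$ can be generated by $r$
elements, then $G$ can be generated by $r+1$ elements.
\end{thm}

\section{Extent estimates}

The $q$-extent of a compact metric space is the largest possible average
distance between $q$ of its points. Our estimates take place in the tangent
space $\R^n$ rather than in its unit sphere, so that the lengths of
geodesics are recorded together with their directions. The first one is the
quadratic form of the extent estimate.

\begin{lem}\label{mean}
Let $V,V'$ be independent random vectors with the same law, supported on a
finite subset of $\R^n$. Then $\E\|V-V'\|^2\le 2\,\E\|V\|^2$.
\end{lem}

\begin{proof}
The left side equals $2\,\E\|V\|^2-2\|\E V\|^2$.
\end{proof}

Call a set \emph{$\delta$-separated} if its distinct points are at distance
at least $\delta$. Let $g$ be a standard Gaussian vector in $\R^n$. The
following is Sudakov's minoration with an explicit constant.

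\begin{lem}\label{sud}
If a finite $\delta$-separated set $W\subset\R^n$ has at least $2^k$ points,
where $k\ge1$ is an integer, then
$$\E\max_{x\in W}\langle g,x\rangle\ge\delta\sqrt{k/2\pi}.$$
\end{lem}

\begin{proof}
Choose distinct points $x_\sigma\in W$ indexed by $\sigma\in\{\pm1\}^k$. Let
$g'$ be a standard Gaussian vector in $\R^k$, and put
$$Y_\sigma=\frac{\delta}{2\sqrt k}\langle g',\sigma\rangle,\qquad
Z_\sigma=\langle g,x_\sigma\rangle .$$
For $\sigma\ne\sigma'$ we have
$\E(Y_\sigma-Y_{\sigma'})^2\le\delta^2\le\E(Z_\sigma-Z_{\sigma'})^2$.
Since $\max_\sigma\langle g',\sigma\rangle=\sum_i|g'_i|$ has expectation
$k\sqrt{2/\pi}$, the lemma follows from Theorem \ref{sf}.
\end{proof}

A single separated subset of the unit ball can have exponentially many
points. The next proposition says that, for a family of such sets whose
mutual angles are almost non-acute, even the \emph{product} of the
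cardinalities is at most exponential in $n$.

\begin{prop}\label{count}
Let $\delta>0$ and $L\ge1$, and let $J\subset\Z$ be finite. For $j\in J$ let
$W_j$ be a non-empty $\delta$-separated subset of the closed unit ball of
$\R^n$. Assume that
$$\langle x,y\rangle\le L\,2^{-|i-j|}
\qquad\text{for all } x\in W_i,\ y\in W_j,\ i\ne j .$$
Then
$$\sum_{j\in J}\log_2\#W_j\le\frac{16\pi}{5\delta^2}\,(2\log_2L+5)\,n .$$
\end{prop}

\begin{proof}
We may discard the sets with one element, and assume that some set remains.
Put $k_j=\lfloor\log_2\#W_j\rfloor\ge1$ and $K=\sum_jk_j$. Then
\begin{equation}\label{floor}
\log_2\#W_j\le\tfrac85\,k_j .
\end{equation}
Indeed, for $k_j=1$ this holds because $\log_23<8/5$, and for $k_j\ge2$
because $k_j+1\le 3k_j/2$.

For $r\in\Z$ let $c_r=\min\{1,L2^{-|r|}\}$, and let
$\Theta=\sum_{r\in\Z}c_r$. With $D=\lceil\log_2L\rceil$ we have
\begin{equation}\label{theta}
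\Theta\le(2D+1)+2L2^{-D}\le 2D+3\le 2\log_2L+5 .
\end{equation}
For any choice of points $x_j\in W_j$ we have
$\langle x_i,x_j\rangle\le c_{i-j}$, also when $i=j$. Hence
$$\Bigl\|\sum_j\sqrt{k_j}\,x_j\Bigr\|^2
\le\sum_{i,j}\sqrt{k_ik_j}\;c_{i-j}
\le\sum_{i,j}\frac{k_i+k_j}2\,c_{i-j}\le\Theta K .$$
Given $g$, apply this to points $x_j\in W_j$ at which $\langle g,\cdot\rangle$
is maximal. We get
$$\sum_j\sqrt{k_j}\,\max_{x\in W_j}\langle g,x\rangle
\le\|g\|\sqrt{\Theta K}.$$
Now take expectations. By Lemma \ref{sud} the left side has expectation at
least $\delta K/\sqrt{2\pi}$, while $\E\|g\|\le\sqrt n$. Therefore
$K\le2\pi\Theta n/\delta^2$. Together with \eqref{floor} and \eqref{theta},
this proves the proposition.
\end{proof}

\section{Lemmas}

Let $X$ be an $n$-dimensional Alexandrov space with non-negative curvature.

\begin{lem}\label{base}
For every finite group $G\subset\Isom(X)$ there is a point $o\in X$ with
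trivial isotropy group whose tangent cone is $\R^n$.
\end{lem}

\begin{proof}
Suppose that an isometry fixes a neighborhood of a point $x$ pointwise. Then
every geodesic starting at $x$ shares an initial segment with its image.
Since geodesics do not branch, the isometry is the identity. Hence the
fixed point sets of the non-trivial elements of $G$ are closed and nowhere
dense, and Theorem \ref{alex}(ii) gives a point as required outside their
union.
\end{proof}

In the rest of this section and in \S5, $G\subset\Isom(X)$ is a finite
abelian group, written additively, with $mG=0$ for some integer $m\ge2$.
Fix a point $o$ as in Lemma \ref{base} and put
$$|a|=d(o,a\cdot o),\qquad a\in G .$$
Then $d(a\cdot o,b\cdot o)=|a-b|$. In particular $|-a|=|a|$ and
$|a+b|\le|a|+|b|$. Moreover, $|a|>0$ for $a\ne0$.

For each $a\ne0$ choose a geodesic from $o$ to $a\cdot o$, and let
$v_a\in T_oX=\R^n$ be the vector of length $|a|$ tangent to it. Put $v_0=0$.
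By Theorem \ref{alex}(i),
\begin{equation}\label{top}
\|v_a\|=|a|,\qquad |a-b|\le\|v_a-v_b\|\qquad\text{for all } a,b\in G .
\end{equation}
This is the only property of $X$ used in the proof of Theorem \ref{t3}.

\begin{lem}\label{type}
For any $a_1,\dots,a_s\in G$,
$$|a_1+\dots+a_s|^2\le 3m^2\sum_{i=1}^s|a_i|^2 .$$
\end{lem}

\begin{proof}
For $I\subset\{1,\dots,s\}$ let $H_I$ be the subgroup generated by the $a_i$
with $i\in I$. For $\tau\ge0$ define a random element $S_\tau\in G$ as
follows. First choose a random set $I$, which contains each index
independently with probability $1-e^{-\tau}$. Then choose $S_\tau$ uniformly
in $H_I$. Put $f(\tau)=\E|S_\tau|^2$.

Let $(I',S'_\tau)$ be an independent copy of $(I,S_\tau)$. The set $I\cup I'$
contains each index independently with probability $1-e^{-2\tau}$. Given $I$
and $I'$, the difference $S_\tau-S'_\tau$ is uniformly distributed in
$H_I+H_{I'}=H_{I\cup I'}$. So $S_\tau-S'_\tau$ has the same law as
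$S_{2\tau}$. We now average \eqref{top} over the triangles with vertices
$o$, $S_\tau\cdot o$, $S'_\tau\cdot o$. By Lemma \ref{mean},
\begin{equation}\label{dbl}
f(2\tau)=\E|S_\tau-S'_\tau|^2\le\E\|v_{S_\tau}-v_{S'_\tau}\|^2\le2f(\tau).
\end{equation}

The function $f$ is a polynomial in $1-e^{-\tau}$, and $f(0)=0$. Only the
sets $I$ with one element contribute to its derivative at $0$, so
$$f'(0)=\sum_{i=1}^s\frac1{\#H_{\{i\}}}\sum_{h\in H_{\{i\}}}|h|^2
\le\frac{m^2}4\sum_{i=1}^s|a_i|^2 .$$
Here we used that every element of $H_{\{i\}}$ is of the form $ra_i$ for an
integer $r$ with $-m/2\le r\le m/2$. Iterating \eqref{dbl} gives
$f(\tau)\le2^lf(2^{-l}\tau)$ for all $l\ge1$. Letting $l\to\infty$, we obtain
\begin{equation}\label{lin}
f(\tau)\le\tau f'(0)\le\frac{\tau m^2}4\sum_{i=1}^s|a_i|^2 .
\end{equation}

Take $\tau=\ln2$, so that $I$ and its complement $I^c$ have the same law.
Write $S=S_\tau$ and $b_I=\sum_{i\in I}a_i\in H_I$. Given $I$, both $S$ and
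$b_I-S$ are uniformly distributed in $H_I$. Averaging the inequality
$|b_I|\le|S|+|b_I-S|$ therefore gives $\E|b_I|\le2\,\E|S|$. Since
$a_1+\dots+a_s=b_I+b_{I^c}$ for every $I$, it follows that
$$|a_1+\dots+a_s|\le2\,\E|b_I|\le4\,\E|S|\le4\sqrt{f(\ln2)} .$$
By \eqref{lin}, the square of the right side is at most
$4\ln2\cdot m^2\sum_i|a_i|^2$, and $4\ln2<3$.
\end{proof}

We call $w\in G$ \emph{reduced} if
$$|w-a|^2\ge|w|^2-120\,m^2|a|^2\qquad\text{for all } a\in G .$$

\begin{lem}\label{angle}
If $w$ is reduced, then $\langle v_w,v_a\rangle\le64\,m^2|a|^2$ for all
$a\in G$.
\end{lem}

\begin{proof}
By \eqref{top},
$$|w|^2-120\,m^2|a|^2\le|w-a|^2\le|w|^2+|a|^2-2\langle v_w,v_a\rangle .$$
Hence $2\langle v_w,v_a\rangle\le(120\,m^2+1)|a|^2$.
\end{proof}

Thus the direction of a reduced element makes an almost non-acute angle with
the direction of every much shorter element. The point of Lemma \ref{type}
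is that reduced elements are plentiful.

\begin{lem}\label{red}
For every $w\in G$ there is a reduced element $w^*\in G$ with
$$|w^*|\le|w|\qquad\text{and}\qquad|w-w^*|\le\frac{|w|}{20}.$$
\end{lem}

\begin{proof}
Put $w_0=w$. If $w_{i-1}$ is not reduced, choose $a_i\in G$ such that
$w_i=w_{i-1}-a_i$ satisfies
$$|w_i|^2<|w_{i-1}|^2-120\,m^2|a_i|^2 .$$
The numbers $|w_i|$ decrease strictly and $G$ is finite. So the process
stops, at a reduced element $w^*=w_s$ with $|w^*|\le|w|$. Let
$b=w-w^*=a_1+\dots+a_s$. Adding the inequalities above, we get
$$120\,m^2\sum_{i=1}^s|a_i|^2\le|w|^2-|w^*|^2
=(|w|+|w^*|)(|w|-|w^*|)\le2\,|w|\,|b| .$$
By Lemma \ref{type}, it follows that
$$|b|^2\le3m^2\cdot\frac{2\,|w|\,|b|}{120\,m^2}=\frac{|w|\,|b|}{20},$$
which is the required estimate.
\end{proof}

\section{Abelian groups of isometries}

\begin{proof}[Proof of Theorem \ref{t3}]
We keep the notation of \S4. For $j\in\Z$ let
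$$B_j=\{a\in G:|a|\le2^j\}.$$
Choose a subset $T_j\subset B_j$ which is maximal with respect to the
property that $|t-t'|>2^{j-1}$ for all distinct $t,t'\in T_j$. By maximality,
$B_j$ is covered by the translates $t+B_{j-1}$ with $t\in T_j$. Hence
$\#B_j\le\#T_j\cdot\#B_{j-1}$. Since $B_j=\{0\}$ for all sufficiently negative
$j$ and $B_j=G$ for all large $j$, there is a finite interval $J\subset\Z$
such that
\begin{equation}\label{prod}
\#G\le\prod_{j\in J}\#T_j .
\end{equation}

For each $t\in G$ fix a reduced element $t^*$ as in Lemma \ref{red}, and put
$$W_j=\{2^{-j}v_{t^*}:t\in T_j\}\subset\R^n .$$
Let us check the hypotheses of Proposition \ref{count}.

First, $\|v_{t^*}\|=|t^*|\le|t|\le2^j$ for $t\in T_j$. So $W_j$ lies in the
closed unit ball.

Secondly, if $t,u\in T_j$ are distinct, then by \eqref{top} and
Lemma \ref{red},
$$\|v_{t^*}-v_{u^*}\|\ge|t^*-u^*|\ge|t-u|-\frac{|t|+|u|}{20}
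>2^{j-1}-\frac{2^j}{10}=\frac25\cdot2^j .$$
Thus $W_j$ is $\frac25$-separated and $\#W_j=\#T_j$.

Finally, let $i<j$, $u\in T_i$ and $t\in T_j$. Since $t^*$ is reduced and
$|u^*|\le2^i$, Lemma \ref{angle} gives
$$\langle2^{-j}v_{t^*},2^{-i}v_{u^*}\rangle
\le2^{-i-j}\cdot64\,m^2\,|u^*|^2\le64\,m^2\,2^{-(j-i)} .$$

Therefore Proposition \ref{count} applies with $\delta=2/5$ and $L=64\,m^2$.
By \eqref{prod},
$$\log_2\#G\le20\pi\,(17+4\log_2m)\,n .$$
Since $20\pi<64$ and $\log_2m\ge1$, the right side is at most
$64\cdot21\,n\log_2m=1344\,n\log_2m$. This proves the theorem.
\end{proof}

\section{Proofs of Theorems 1.1, 1.2 and 1.4}

\begin{proof}[Proof of Theorem \ref{t4}]
By Theorem \ref{cg}(i), the group $H_1(M;\Z)$ is finitely generated. By the
universal coefficient theorem it is then enough to treat $\mathbb F=\Z_p$
with $p$ prime. The kernel of $\pi_1(M)\to H_1(M;\Z_p)\cong\Z_p^k$ defines a
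connected regular covering of $M$. It is a complete $n$-manifold with
non-negative sectional curvature, on which $\Z_p^k$ acts freely by
isometries. By Theorem \ref{t3}, $k\le1344\,n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $G\subset\Isom(X)$ be finite, and let $P$ be a Sylow $p$-subgroup of $G$
with Frattini subgroup $\Phi$. Then $P/\Phi\cong\Z_p^k$ for some $k$, and by
Burnside's basis theorem $P$ is generated by $k$ elements.

By Theorem \ref{alex}(iii), $X/\Phi$ is an $n$-dimensional Alexandrov space
with non-negative curvature, and $P/\Phi$ acts on it by isometries. By
Lemma \ref{base}, some point of $X$ has trivial isotropy in $P$. Its image in
$X/\Phi$ has trivial isotropy in $P/\Phi$, so this action is effective.
Theorem \ref{t3} now gives $k\le1344\,n$. As this holds for every prime $p$,
Theorem \ref{gl} shows that $G$ is generated by $1344\,n+1$ elements.
\end{proof}

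\begin{proof}[Proof of Theorem \ref{t1}]
Every subgroup of $\pi_1(M)$ is the fundamental group of a covering of $M$,
which is again complete and non-negatively curved. So it suffices to treat
$\pi_1(M)$ itself. By Theorem \ref{cg}(i) we may replace $M$ by a closed
manifold of no larger dimension, and thus assume that $M$ is closed.

Write the universal cover as $N\times\R^l$, as in Theorem \ref{cg}(ii). There
are exact sequences
$$1\to F\to\pi_1(M)\to\Gamma\to1,\qquad 1\to\Z^l\to\Gamma\to Q\to1,$$
where $F$ is the finite kernel of the action on $\R^l$ and $Q\subset O(l)$ is
finite. The group $F$ acts effectively by isometries on the non-negatively
curved $(n-l)$-manifold $N$, and $Q$ acts effectively by isometries on
$\R^l$. By Theorem \ref{t2}, $F$ is generated by $1344(n-l)+1$ elements and
$Q$ by $1344\,l+1$ elements. (If one of the two factors is a point, the
corresponding group is trivial.) Consequently $\pi_1(M)$ is generated by at
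most
$$\bigl(1344(n-l)+1\bigr)+l+\bigl(1344\,l+1\bigr)\le1345\,n+2\le1350\,n$$
elements.
\end{proof}

\end{document}
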